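\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Escape from nearly circular orbits\\ in the planetary three-body problem}
\author{Claude}
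\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two planets start arbitrarily close to two prograde circular Keplerian motions in a plane. The radii are fixed and different, and their ratio is less than a universal constant $a_*>1$. We prove that the outer planet escapes to infinity for an open set of such initial conditions. This holds for every small enough mass $\mu$ of the inner planet, and every mass of the outer planet that is small enough in terms of $\mu$. For these radii and masses it gives the wandering domains conjectured by Herman.

The outer planet drifts by Arnol'd diffusion along a mean motion resonance of order about $\mu^{-1/3}$ until its ellipse touches the inner orbit. A chain of close encounters then expels it. The resonance is exponentially narrow, and we prove the required non-degeneracy conditions at every eccentricity along it, without numerical computations or genericity assumptions.
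\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Wandering motions of a planetary system}

Near the circular coplanar motions of a planetary system, invariant tori fill a set of positive measure \cite{Arn63,Fej04}. Little is known about the fate of the other orbits. Herman \cite{Her98} asked whether the non-wandering set of the $N$-body problem is nowhere dense in every energy level, and proposed a local problem as a first step.

\begin{conjecture}[Herman]\label{conj}
Fix different circular orbits around the Sun, described in the same direction in one plane. Every neighborhood of these motions contains wandering domains when the masses of the planets are small.
\end{conjecture}

A wandering domain cannot stay in a region of finite volume. So the conjecture requires much more than a drift of the elliptic elements.

F\'ejoz, Guardia, Kaloshin and Rold\'an \cite{FGKR} took a step towards it, using Arnol'd's mechanism \cite{Arn64}. In the restricted planar elliptic problem with mass ratio $10^{-3}$, they found orbits whose eccentricity grows from $0.48$ to $0.67$ along the $1:7$ resonance, and from $0.59$ to $0.91$ along the $3:1$ resonance. Their non-degeneracy hypotheses are checked numerically, and the exponential smallness of the splitting keeps them from letting the mass ratio tend to zero. The stochastic nature of this drift is studied in \cite{GKMR}, again under numerical hypotheses. Computer-assisted proofs of diffusion near the collinear equilibria are given in \cite{CG23,CG25}.

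Analytic proofs exist in other regimes: near parabolic motions \cite{DKRS}, near collisions \cite{Bol06}, and for the spatial four-body problem with widely separated orbits \cite{CFG22,CFG23}. The paper \cite{CFG22} deduces a weak form of Conjecture~\ref{conj}, on non-recurrent orbits of truncated secular systems. Wandering domains have been constructed for nearly integrable Gevrey maps \cite{LMS}. The preprint \cite{Gul} treats diffusion for generic analytic Hamiltonians, and does not decide the question for any given one. We know of no published proof of escape from a small neighborhood of the circular motions in Conjecture~\ref{conj}.

\subsection{Main results}

Consider the Newtonian three-body problem with masses $1,m_1,m_2$, in the plane or in space. A state consists of the heliocentric positions and velocities of the two planets.

\medskip
\noindent\textbf{Main Result.} {\em There exists $a_*>1$ with the following property. Take a state in which, for zero masses, the first planet describes the circle of radius $1$, and the second one describes, in the same plane and direction, an ellipse with
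\[
1<a<a_*,\qquad 0\le e<1-1/a .
\]
Let $\mathcal V$ be any neighborhood of this state. Then for every small enough $m_1>0$ there exists $m_*>0$ such that, for $0<m_2<m_*$, the set $\mathcal V$ contains a non-empty open set of wandering points. Along their orbits the first planet stays bounded and the second one goes to infinity with positive speed.}
\medskip

The case $e=0$ gives the conclusion of Conjecture~\ref{conj} for two planets, for these radii and masses.

\subsection{Refinements and comments}

The radii are fixed first, then the neighborhood, and then the masses. The initial conditions are therefore as close to an integrable system as one wishes. If $e=0$, $\mathcal V$ is small, $m_2=0$ and the inner orbit is exactly circular, the Jacobi integral forbids close encounters, and in the plane KAM tori confine the outer body forever.

We do not prove the whole conjecture. The ratio of the radii must be less than $a_*$, which we have not computed. The bound $m_*$ depends on $m_1$, so we do not treat masses that tend to zero with a fixed ratio, as in the formulation recalled in \cite{CFG22}. We do not estimate the escape time or the size of the wandering domain.

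\subsection{Sketch of the proof}

As in \cite{FGKR}, we follow a family of hyperbolic periodic orbits of the restricted circular problem, with mass ratio $\mu$, and let a small eccentricity of the primaries drive the Jacobi constant. One needs a homoclinic crossing and a non-zero Melnikov integral on \emph{every} level, since a single bad level could stop the drift.

\begin{enumerate}
\item We let the resonance depend on $\mu$. Its order is about $\mu^{-1/3}$. The renormalized return map is then close to a standard map, with one or two harmonics, far into the complex domain (Section~\ref{sec:ren}). The reduction to a standard map goes back to Chirikov \cite{Chi79}, and the complex flow box to Lazutkin \cite{Laz,Gel99}. The harmonics come from the complex singularities of the perturbing function, as in Poincar\'e \cite[Ch.~VI]{Poi} (Appendix~\ref{app}).
\item We exclude saddle connections without estimating the splitting (Section~\ref{sec:conn}). A connection would extend to a compact Riemann surface of complex orbits. This is a local variant of Ushiki's theorem on entire maps \cite{Ush}.
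\item We show that the Melnikov integral does not vanish (Section~\ref{sec:ell}). It is exponentially small, and we control it with the interpolating vector fields of Gelfreich and Vieiro \cite{GV}.
\item At the end of the family, the unstable manifold reaches the inner planet. Close encounters then raise the Jacobi constant until escape is possible (Section~\ref{sec:esc}). This last stage uses second species orbits, in the spirit of \cite{BM00,Bol06}.
\end{enumerate}

\subsection{Main theorems for the restricted problem}

Call the bodies the Sun, Jupiter and the asteroid, with masses $1-\mu$, $\mu$ and $0$. Jupiter has semi major axis $1$ and eccentricity $e_0$. Use its true anomaly as the time $t$, and divide the heliocentric position of the asteroid by the Sun--Jupiter distance. Let $(r,\phi)$ be the resulting polar coordinates, with Jupiter at $(1,0)$. Let $(L,\ell,G,g)$ be the Delaunay variables, with $g$ measured from Jupiter. Let $u$ and $v$ be the eccentric and true anomalies, and $\varpi=g+t$. The Hamiltonian is
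\begin{gather*}
H=J+\frac{e_0\cos t}{1+e_0\cos t}\,\Omega,\qquad J=-\frac1{2L^2}-G-\mu R,\qquad \Omega=\frac{r^2}2+\frac1r+\mu R,\\
R=(r^2-2r\cos\phi+1)^{-1/2}-\frac1r-r\cos\phi .
\end{gather*}
Thus $\dot H=-e_0\Omega\sin t+O(e_0^2)$. We speak of the \emph{circular problem} if $e_0=0$ and of the \emph{elliptic problem} otherwise. In the circular problem, direct differentiation gives
\begin{equation}\label{eq:S}
\Omega e^{it}=\frac d{dt}\bigl(\cU e^{it}\bigr)-\mu Se^{it},
\end{equation}
where subscripts denote derivatives and
\begin{align*}
\cU&=r\dot r-\tfrac i2r^2+2i(J+G)-e^{i\phi}\bigl(\dot r+i(G/r-1/G)\bigr),\\
S&=R+(r-e^{i\phi})R_r+i\bigl(2-e^{i\phi}(r^{-1}+G^{-2})\bigr)R_\phi .
\end{align*}

\begin{definition}\label{def:active}
Let $\gamma$ be a hyperbolic periodic orbit of the circular problem whose period is congruent modulo $2\pi$ to some $\alpha\in(0,1)$. Let $w$ be a smooth extension of the unique function on $\gamma$ with $\dot w+iw=\Omega$. We call $\gamma$ \emph{active} if it has a homoclinic orbit, transverse within its level of $J$, along which
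\[
M=\int_{-\infty}^{\infty}(\Omega-\dot w-iw)e^{it}\,dt\ne0 .
\]
\end{definition}

The integral $M$ does not depend on the extension. It plays the role of the function $\widetilde B$ of \cite{FGKR}.

\begin{theorem}\label{th:family}
There exists $\omega_*$ with the following property. Let $p/q\ge\omega_*$ be rational, let $a=(1+q/p)^{2/3}$, and let $0<e_-<e_c:=1-1/a$. For every small enough $\mu>0$ the circular problem has a smooth family of active periodic orbits $\gamma_J$, $J_0\le J\le J_1$. As $\mu\to0$, their semi major axes tend to $a$, the eccentricities of $\gamma_{J_0}$ and $\gamma_{J_1}$ tend to $e_-$ and $e_c$, and $\gamma_{J_0}$ becomes dense in the Keplerian torus with elements $(a,e_-)$.
\end{theorem}

\begin{theorem}\label{th:escape}
In the same setting, let $\mu$ be small enough and take an open set that meets $\gamma_{J_0}$. For every small enough $e_0>0$, some orbit of the elliptic problem starts in this set, drifts along the family $\gamma_J$ up to $J_1$, and later escapes to infinity with positive speed.
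\end{theorem}

We argue along sequences $\mu\to0$ on which $J$ converges, and pass to subsequences freely. The symbols $C$, $O$, $o$ and $\asymp$ refer to such a sequence.

\section{The circular problem}

\subsection{The return map}

Put $\psi=\ell+g$, $\Gamma=L-G$ and $\omega=1/(L^3-1)$. For $\mu=0$, $\omega$ is a decreasing function of $\Gamma$ on each level of $J$, and we keep this function for $\mu>0$. Let $\Phi$ be the return map to the section $\psi=\pi$ in a level of $J$. We use the coordinates $\Gamma$ and $\sigma=\ell+\pi\omega$. For $\mu=0$, $\sigma$ is the mean anomaly at the next conjunction $\psi=0$. The map $\Phi$ is exact symplectic, and we write it as
\[
\Gamma'=\Gamma+\Delta\Gamma,\qquad \sigma'=\sigma+\Delta\sigma+2\pi\omega(\Gamma').
\]
To one return, starting with $\varpi=\varpi_0$, we attach
\[
T=\Delta\varpi,\qquad f=\mu\int Se^{i(t-\varpi_0)}dt .
\]
The first order terms are given by integrals over one Keplerian return:
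\[
W=\frac1\omega\int R\,dt,\qquad V_T=-\frac1\omega\int R_G\,dt,\qquad V_f=\frac1\omega\int Se^{-ig}\,dt .
\]
They are $2\pi$-periodic in $\sigma$, and $W$ and $V_T$ are even. We write $W'=W_\sigma$ and $[V]_m=\frac1{2\pi}\int_0^{2\pi}Ve^{im\sigma}d\sigma$.

Consider a sequence of Keplerian ellipses outside the unit circle, with $\omega\to p/q$ and with $e$ converging in $(0,e_c]$. Appendix~\ref{app} defines a parameter $\tau$ that vanishes exactly when $J=-3/2$. There are three cases:
\[
\text{(I) }\lim e<e_c,\ \lim\tau\neq0;\qquad\text{(II) }\tau\to0;\qquad\text{(III) }e\to e_c .
\]
The next proposition is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:W}
Let $p/q$ be large enough.

{\rm(a)} There are $\rho>0$ and a $2\pi$-periodic set $\Sigma$, with at most six points per period, that contains $\pm i\rho$, lies within $o(1)$ of $\pm i\rho+2\pi\ZZ$, and does not meet the strip $|\Im\sigma|<\rho$. Put $\delta=\min(1,\dist(\sigma,\Sigma))$. In the strip,
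\begin{equation}\label{eq:34}
\dist(\Re\sigma,2\pi\ZZ)\le C\delta^{3/4}.
\end{equation}
Within $\delta/C$ of any point of the strip, $W$ is holomorphic and $W=O(\delta^{-1/3})$.

{\rm(b)} In cases {\rm(I)} and {\rm(II)} one may also vary $\Gamma$ by $\delta/C$. On this domain $V_T,V_f=O(\delta^{-4/3})$. If $\mu\le\delta^{7/3}/C$, then $\Phi,T,f$ are holomorphic there, and
\[
(\Delta\Gamma,T,f)=\mu\omega\,(W',V_T,V_f)+O(\mu^2\delta^{-11/3}),\qquad \Delta\sigma=O(\mu\delta^{-4/3}).
\]
The same holds in case {\rm(III)} away from $\sigma\in2\pi\ZZ$.

{\rm(c)} Suppose that $Q\omega\in\ZZ$, with integers $Q\to\infty$, and put $w_m=mQe^{mQ\rho}[W]_{mQ}$. In case {\rm(I)}, $w_m\to\cA$ uniformly in $m\ge1$, and $\cA$ is larger than an absolute positive constant. In case {\rm(II)}, with $w_*=(Q^{-1/3}+|\tau|^{1/2})^{-1}$,
\[
w_1,w_2\ge1/C,\qquad w_1+w_2\ge w_*/C,\qquad |w_m|\le Cm\,w_* .
\]

{\rm(d)} In the same two cases, $[V_T]_0\ge1/C$, and $[V_T]_{\pm Q}$ and $[V_f]_{\pm Q}$ are $O(Q[W]_Q)$. If $V=V_f-\frac{[V_f]_0}{[V_T]_0}V_T$, then $([V]_Q+[V]_{-Q})/(Q[W]_Q)$ has a non-zero limit.

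{\rm(e)} In case {\rm(III)}, $[V_f]_0$ has a non-zero limit. There is an analytic function $d(\Gamma,J)$, equal to $\rho^2$ on non-crossing ellipses, such that near $\sigma=0$, with $b=\sigma^2+d$ and $l=\log(1/|b|)$, we have $\Sigma=\{b=0\}$ and
\[
W=-\cA\log b+W_1\,b\log b+W_2,\qquad V_T=\cA_T/b+O(l).
\]
Here $W_1,W_2$ are analytic, and $\cA,\cA_T$ are positive analytic functions of $(\Gamma,J)$. As $p/q\to\infty$, $\cA\to6$, and $c:=\frac1{2\pi}\partial_\omega d$, taken at fixed $J$, is negative and tends to $0$. If $|\arg b|<\pi$ and $\epsilon=\mu l/|b|$ is small, then
\begin{gather*}
\Delta\sigma=\mu\omega\cA d_\Gamma/b+O(\mu l+\epsilon^2),\qquad
\Delta\Gamma=\mu\omega W'-(\Delta\sigma)^2/d_\Gamma+O\bigl((|\sigma|+|b|+\epsilon)\epsilon^2\bigr),\\
T=\mu\omega V_T+O(\epsilon^2),\qquad f=iE\,\Delta(G+1/G)+O(\mu l),
\end{gather*}
where $E$ is analytic in $(\sigma,\Gamma)$ and equals $1$ at $\sigma=0$.
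\end{proposition}

\subsection{Renormalization near a resonance of high order}\label{sec:ren}

Fix a large number $\Lambda_*$, to be chosen in Section~\ref{sec:choice}. Constants called $C_*$ depend only on $\Lambda_*$, and $p/q$ is large in terms of $\Lambda_*$. For each small $\mu$ choose integers $P,Q$ with $Pq-pQ=1$ such that, at $\omega=P/Q$,
\[
\Lambda:=2\pi\omega|\omega_\Gamma|\,\mu Q^3\longrightarrow\Lambda_* .
\]
Our resonance is $\omega=P/Q$. Put $Y=2\pi Q^2(\omega-P/Q)$ and $\widetilde W(\sigma)=\sum_{n=0}^{q-1}\bigl(W(\sigma+2\pi n/q)-[W]_0\bigr)$.

From now on $W,V_T,V_f,\rho,d$ are frozen at a reference value $Y=Y^0$ on the level $J$. In cases (I) and (II), $Y^0=0$. In case (III) put $A=\Lambda\cA$, with $\cA$ taken at $Y=0$, and let $Y_*$ be the limit of $\frac\Lambda{2\pi}(\widetilde W+\cA\log b)$ as $\sigma,d\to0$. Given a bounded number $I^0$, which is zero until Section~\ref{sec:reach}, define $Y^0$ and $D$ by
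\begin{equation}\label{eq:Y0}
Y^0-\frac A{2\pi}\log\frac{\pi^2+D}{Q^2}+Y_*=I^0,\qquad D=Q^2d\big|_{Y=Y^0}.
\end{equation}
The solution is unique because $\partial D/\partial Y^0=c<0$. The number $D$ decreases as $J$ increases through the tangency value. We let $J_1$ be the first level at which $2Ae^{-\sqrt D}=1000$ for $I^0=0$, and $J_0$ the level of the ellipse $(a,e_-)$. We only consider $J_0\le J\le J_1$.

Let $F$ be $\Phi^q$ followed by $\sigma\mapsto\sigma-2\pi p$, and let $\cR$ be $\Phi^Q$ followed by $\sigma\mapsto\sigma-2\pi P$. These maps commute, and $F$ advances $\sigma$ by about $2\pi/Q$. Define
\[
I=Y+\frac\Lambda{2\pi}\widetilde W(\sigma),\qquad
\theta=\Theta(\sigma,I)=Q\sigma-\frac q{2\pi}\int_0^\sigma\Bigl(I-\frac\Lambda{2\pi}\widetilde W\Bigr)d\sigma .
\]

\begin{lemma}\label{lem:box}
On the set $|\Re\sigma+\pi/q|<1/C$, $|\Im\sigma|<\rho+1/C$, $|I|<Q^{2/5}$, one can change $(\theta,I)$ by $O((1+|I|^2)/Q)$ into real analytic coordinates in which $F(\theta,I)=(\theta+2\pi,I)$ and $d\theta\wedge dI$ is a constant multiple of $d\sigma\wedge d\Gamma$.
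\end{lemma}

\begin{proof}
By Proposition~\ref{prop:W}(b), $F$ differs from this translation by $O((1+|I|^2)Q^{-2})$ in $\theta$ and $O((1+|I|)Q^{-2})$ in $I$.

On a $\theta$-rectangle with sides of order $Q$, the equation $\chi(\theta+2\pi)-\chi(\theta)=\chi_1(\theta)$ has a holomorphic solution, linear in $\chi_1$, with $\sup|\chi|\le CQ\sup|\chi_1|$. Indeed, split $\chi_1$ by a cutoff in $\Re\theta$, and sum one part to the left and the other to the right. This gives a smooth solution whose $\bar\partial$-derivative is periodic and bounded. Subtract the convolution of this derivative with $\frac1{2\pi}\cot(\theta/2)$.

For each $I$ the conjugacy equation is now a contraction, and its solution is at most $CQ$ times the above errors. By Cauchy's estimates the normalized area form has density $1+O((1+|I|)/Q)$. This density is periodic in $\theta$. We replace $I$ by its primitive with respect to $I$.
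\end{proof}

In these coordinates $\cR$ is a map of the cylinder. It is exact. Indeed, $\Gamma d\sigma$ is a multiple of $Id\theta$ plus a differential $d\chi$, and the action of $F$ is $\chi\circ F-\chi$ up to a constant. Since $F$ and $\cR$ commute, the action of $\cR$ minus $\chi\circ\cR-\chi$ is periodic.

Put $h=q\rho/2\pi$, and define the bounded real number $y_0$ by $iy_0=-\frac{q\Lambda}{4\pi^2}\int_0^{i\rho}\widetilde W$. Put
\[
z_\pm=\exp(\mp i\theta+hI+y_0-Q\rho).
\]
Let $A_m=\Lambda w_m$ in case (II), and $A_m=A=\Lambda\cA$ in cases (I) and (III).

\begin{lemma}\label{lem:pass}
On $|I-I^0|\le10^7$, $|z_\pm|\le1/2$, the map $\cR$ is holomorphic and is given by
\[
I'=I+i\sum_{m\ge1}A_m(z_+^m-z_-^m),\qquad \theta'=\theta+I'+h\sum_{m\ge1}A_m(z_+^m+z_-^m),
\]
with errors $o(1)$ in cases {\rm(I)} and {\rm(II)}, and at most $C_*|c|+o(1)$ in case {\rm(III)}.
\end{lemma}

\begin{proof}
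Start at a point $\sigma_{\rm in}$ with $\Re\sigma_{\rm in}=-\pi/q+O(1/Q)$. Choose $n$ with $|\Re\theta+2\pi n|\le\pi$, and solve $\Theta(\hat\sigma,I)=\theta+2\pi n$. Then $\Re\hat\sigma=O(1/Q)$, $|\Im\hat\sigma|\le\rho-1/(2Q)$, and
\begin{equation}\label{eq:hat}
Q\hat\sigma=\theta+2\pi n\pm i(hI+y_0)+O\bigl(|\hat\sigma\mp i\rho|^{2/3}\bigr).
\end{equation}
Number the $\Phi$-iterates $(\sigma_j,Y_j)$ so that $j=0$ is the $qn$-th one. We compare $\sigma_j$ with $\hat\sigma_j=\hat\sigma+2\pi jP/Q$, which runs once through $\hat\sigma+2\pi\ZZ/Q$ modulo $2\pi$. Put $\xi_j=Q(\sigma_j-\hat\sigma_j)$ and $\delta_j=\delta(\hat\sigma_j)$. By Proposition~\ref{prop:W}(a),
\begin{equation}\label{eq:sums}
\delta_j\ge\frac1{2Q},\qquad \frac{|j|}Q\le C\delta_j^{3/4},\qquad \sum_j\delta_j^{-s}\le CQ^{\max(s,1)}\quad(s\neq1).
\end{equation}
Write
\[
Y_{j+1}=Y_j-\frac\Lambda QW'(\sigma_j)+\epsilon_j,\qquad \xi_{j+1}=\xi_j+\frac{Y_{j+1}}Q+\epsilon_j' .
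\]

\emph{Cases {\rm(I)} and {\rm(II)}.} Assume inductively that $Y_j=O(Q^{1/3})$ and $|\xi_j|\le Q\delta_j/C$. Then $\epsilon_j=O(Q^{-8/3}\delta_j^{-7/3})$ and $\epsilon_j'=O(Q^{-2}\delta_j^{-4/3})$. For $j\in q\ZZ$ put $I_j=Y_j+\frac\Lambda{2\pi}\widetilde W(\sigma_j)$. Since $F$ advances $\sigma$ by $2\pi/Q+O(Q^{-5/3})$, Taylor's formula gives
\[
|I_{j+q}-I_j|\le CQ^{-2}\delta_j^{-7/3}(1+Q^{1/3}\delta_j).
\]
By \eqref{eq:sums},
\begin{equation}\label{eq:var}
\sum|I_{j+q}-I_j|\le CQ^{1/3},\qquad \sum|I_{j+q}-I_j|\frac{|j|}Q\le CQ^{-5/12}.
\end{equation}
The first bound recovers the assumption on $Y_j$, whose constant enters only terms of lower order. For $j<0$, one step of $F$ increases $\Theta(\sigma_j,I)$ by
\[
2\pi+\frac qQ(I_j-I)+O\bigl(Q^{-2}\delta_j^{-4/3}+Q^{-5/3}\delta_j^{-1/3}\bigr).
\]
By the second bound in \eqref{eq:var}, the deviations from $2\pi$ add up to $O(Q^{-5/12})$. It follows, first for $j\le0$ and then for $j>0$, that
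\[
|\xi_j|\le C\bigl(Q^{-5/12}+Q^{1/3}|j|/Q\bigr)=o(Q\delta_j).
\]
This closes the induction and gives
\begin{equation}\label{eq:pos}
Q^{-2}\sum_j\delta_j^{-7/3}|\xi_j|=O(Q^{-1/12}).
\end{equation}
Therefore
\[
I'-I=-\frac\Lambda Q\sum_jW'(\hat\sigma_j)+o(1)=2\Lambda\sum_{m\ge1}w_me^{-mQ\rho}\sin(mQ\hat\sigma)+o(1).
\]
Next sum the increments of $\xi_j$. By \eqref{eq:var} we may replace $I_j$ by $I$ for $j<0$ and by $I'$ for $j\ge0$. Since $\widetilde W$ has mean zero, the total is $I'-\frac q{2\pi}(\hat\sigma-\sigma_{\rm in})(I'-I)+o(1)$. Hence
\[
\theta'=\theta+I'-\frac q{2\pi}\hat\sigma(I'-I)+o(1).
\]
Now use \eqref{eq:hat} and $w_m=O(mQ^{1/3})$. The corrections of Lemma~\ref{lem:box} are $O(1/Q)$ at the start and $O(Q^{-1/3})$ at the end, so they contribute $o(1)$.

\emph{Case {\rm(III)}.} The frozen function $W$ obeys the same bounds, and also $|W''|\le20\delta^{-2}$ near $\sigma=0$. Put $B_j=(Q\hat\sigma_j)^2+D$, with $\hat\sigma_j$ reduced modulo $2\pi$, so that $|B_j|\ge(Q\delta_j)^2$. Add $|I_j-I^0|\le C_*$ to the inductive assumptions. Near $\sigma=0$, \eqref{eq:Y0} then gives $|Y_j-Y^0|\le C_*\log(2+|B_j|)$. Freezing thus changes $Q^2b$ by at most $C_*|c|\log(2+|B_j|)$.

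By Proposition~\ref{prop:W}(e), the leading term of $\epsilon'_j$ has size $A|c|/|B_j|$, and the quadratic term of $\epsilon_j$ has size $A^2|c|/|B_j|^2$. The remainders there are $O(\log^3Q/(Q|B_j|))+O(Q^{-2}\log Q)$. Together with the freezing error this gives
\[
|\epsilon_j|+|\epsilon'_j|\le\bigl(C_*|c|+o(1)\bigr)(Q\delta_j)^{-3/2}.
\]
These errors add at most $C_*|c|+o(1)$ to $I_j$ and to $\xi_j$. Since $Q^{-2}\sum|W''(\hat\sigma_j)|$ is bounded by an absolute constant, the induction closes, and the preceding argument applies with this additional error. Finally,
\[
-\frac\Lambda Q\sum_jW'(\hat\sigma_j)=\frac{A\sin Q\hat\sigma}{\cosh\sqrt D-\cos Q\hat\sigma}+o(1),
\]
whose Fourier series is the stated one.
\end{proof}

\begin{remark}\label{rem:real}
The argument in case (III) also applies to bounded $D\ge-2$, as long as the points $\hat\sigma_j$ have $\Re b>0$ and stay $1/(2Q)$ away from the zeros of $b$. In the definition of $\Theta$ one then reads $\log|b|$. So for real $|\theta|\le\pi$ with $\theta^2+D\ge2$,
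\begin{equation}\label{eq:real}
I'=I+\frac{A\sin\theta}{\cosh\sqrt D-\cos\theta},\qquad\theta'=\theta+I' .
\end{equation}
For all $|\theta|\le\pi$ the argument applies up to the iterate $j=0$, where $Q\sigma=\theta$ and $Q^2b=\theta^2+D$. The errors are at most $C_*|c|+o(1)$. They are bounded in the same way on a complex neighborhood, and hence in $C^1$.
\end{remark}

\subsection{The saddle and its invariant manifolds}

\begin{definition}\label{def:std}
A sequence of exact, real analytic cylinder maps $\cR$ is \emph{standard} if there are $K>0$, $\varkappa\ge0$ and bounded real $h$ with the following properties. Put $Z_\pm=\frac K2e^{\mp i\theta+hI}$ and $\|Z\|=|Z|+\varkappa|Z|^2$.

{\rm(H1)} On $|I|<10^6$, $\|Z_\pm\|<10^6$, the map is holomorphic and
\[
I'=I+ik(Z_+)-ik(Z_-)+\cE,\qquad\theta'=\theta+I'+hk(Z_+)+hk(Z_-)+\cE .
\]
Here $k'(0)=1$ and $|k(Z)-Z-\varkappa Z^2|\le\|Z\|/10$. Each $\cE$ stands for a function of $I$ that is $o(1)$, plus a term $o(\|Z_+\|+\|Z_-\|)$.

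{\rm(H2)} Either there is $\eta\to0$ with $K=o(\eta^2)$ and $\varkappa\eta^2\to0$ (the \emph{small case}), or $\cR$ converges to the standard map $I'=I+K\sin\theta$, $\theta'=\theta+I'$ with $0<K\le1000$ (the \emph{large case}).
\end{definition}

For our maps take $Z_\pm=A_1z_\pm$, $k(Z)=\sum A_m(Z/A_1)^m$ and $\varkappa=A_2/A_1^2$. The bound on $k$ holds in cases (I) and (III) because $\Lambda_*$ is large. In case (II) it follows from Proposition~\ref{prop:W}(c), since $w_*\to\infty$. A periodic error that is $o(1)$ on $|z_\pm|\le1/2$ equals its mean plus $o(|z_+|+|z_-|)$ on $|z_\pm|\le1/4$. So cases (I) and (II) give standard sequences in the small case, with $\eta=1/Q$. We return to case (III) in Section~\ref{sec:choice}.

Consider a standard sequence in the small case. Integrate $I'd\theta'-Id\theta$ over real $\theta$ at fixed complex $I$. By exactness, the mean of $I'-I$ is $O(K^2)$. The fixed point equations, with the one for $I$ divided by $K$, therefore converge to $I=0$, $\sin\theta=0$. So there is a unique fixed point with $|\theta|,|I|<1/10$. It is a saddle and it tends to the origin. The same holds in the large case. We move the saddle to the origin, which only shrinks the domain in (H1) slightly.

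In the small case put $\lambda=\sqrt K$, $\mathsf z=Ke^{|\Im\theta|}$ and $\zeta=\mathsf z\min(1,\dist(\theta,2\pi\ZZ))$. For $\mathsf z\le\eta^2$ and $I=O(\eta)$,
\begin{equation}\label{eq:pend}
I'-I=K\sin\theta+o(\zeta)+O(\mathsf z|I|),\qquad\theta'-\theta=I+o(I)+O(\zeta).
\end{equation}
We use the coordinates $(s,\upsilon)$ given by the separatrix of the pendulum:
\[
\theta=4\arctan e^{\lambda s},\qquad I=\upsilon\,\iota(s),\qquad\iota(s)=2\lambda/\cosh\lambda s .
\]
The poles are $\pm s_*$, where $s_*=i\pi/2\lambda$ and $s$ is taken modulo $4s_*$. Let $\cD^u$ be the set where
\[
\Re s<\dist(\Im s,\pm\Im s_*)-C/\eta,
\]
and let $\cD^s=-\cD^u$. On these sets $\sqrt{\mathsf z}\asymp\lambda+1/\dist(s,\pm s_*)$ and $\zeta\asymp\sqrt{\mathsf z}\,|\iota|$. Let $\Diamond$ be the component of $\cD^u\cap\cD^s$ that contains $0$.

\begin{lemma}\label{lem:graph}
The unstable manifold of $\theta=0$ contains a holomorphic graph $\upsilon=\upsilon^u(s)$ over $\cD^u$. The stable manifold of $\theta=2\pi$ contains a holomorphic graph $\upsilon=\upsilon^s(s)$ over $\cD^s$. Both functions are $1+o(1)$.
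\end{lemma}

\begin{proof}
Suppose that we have a graph with $|\upsilon-1|\le1/10$ over $\cD^u-n/2$. This is true for large $n$. By \eqref{eq:pend}, $s'=s+\upsilon+o(1)$ and $\upsilon'=\upsilon+o(1)$. By Rouch\'e's theorem the image contains a graph over $\cD^u-(n-1)/2$.

The energy $I^2/2+K(\cos\theta-1)=\iota^2(\upsilon^2-1)/2$ changes by $o(\sqrt{\mathsf z}|\iota|^2)$ in one step. Backward orbits recede linearly from the poles, so the sum of $\sqrt{\mathsf z}|\iota|^2$ along the backward orbit of $s$ is $O(|\iota(s)|^2)$. Hence $\upsilon=1+o(1)$ on the new graph, uniformly in $n$, and the induction continues down to $n=0$. The stable case is the same.
\end{proof}

\subsection{Absence of saddle connections}\label{sec:conn}

\begin{proposition}\label{prop:cross}
For all but finitely many terms of a standard sequence, the upper unstable branch of $0$ crosses the upper stable branch of $2\pi$ with finite odd order. In the small case there is such a crossing at a real point $s=O(1)$ of the two graphs. The same holds for the lower branches.
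\end{proposition}

\begin{proof}
The change $(\theta,I,h)\mapsto(-\theta,-I,-h)$ exchanges the branches, so we consider the upper ones.

For the standard map, $\theta_n$ is convex and increasing along the unstable branch as long as it lies in $(0,\pi)$. So the branch reaches $\theta=\pi$, at a point that is homoclinic by reversibility. The branches do not coincide, by Ushiki's theorem that an automorphism of $\mathbb C^2$ has no saddle connection \cite{Ush}. By exactness they cross within one iterate of this point (see also \cite{Oli}). The crossing persists, which settles the large case.

In the small case, exactness shows that $\upsilon^u-\upsilon^s$ changes sign at a real $s=O(1)$, unless it vanishes identically on $\Diamond$. Assume that it does vanish identically.

\emph{Step 1: admissible orbits.} Put $\vartheta=\theta+ihI$, so that $Z_+=\frac K2e^{-i\vartheta}$. Along an orbit in $\Im\vartheta\ge0$ put $\Delta_n=\vartheta_{n+1}-\vartheta_n$. By (H1),
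\begin{equation}\label{eq:second}
\Delta_n=I_{n+1}+o(1),\qquad\Delta_n-\Delta_{n-1}=ik(Z_{+,n})+o(\|Z_{+,n}\|)+O(|Z_{-,n}|).
\end{equation}
Fix a constant $y_1$ such that the last term is at most $\|Z_+\|/100$ for $\Im\vartheta\ge y_1$. Choose $y_2$ such that, on the line $\Im\vartheta=y_2$, the number $m=\|Z_+\|$ is $10^3$ or $10^5$ and $\varkappa|Z_+|\notin(1/3,3)$. On this line $|k|\ge2m/5$. Let $\cB=\{y_1<\Im\vartheta<y_2,\ |I|<10^5\}$.

Call a complex orbit from $0$ to $2\pi$ \emph{admissible} if $-\pi/4<\Re\vartheta_n<9\pi/4$ for all $n$, and if it consists of three consecutive parts: one on the unstable graph, a finite and possibly empty one in $\cB$, and one on the stable graph. We take the first and last parts as long as possible. Complex conjugates of such orbits are also called admissible.

The orbits in the unstable manifold, other than the saddle, form a complex torus. Let $\cC$ be the set of admissible orbits near which the condition of landing on the stable graph holds identically. It is open in this torus and contains the real upper branch.

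Let $\xi^u,\xi^s$ be linearizing coordinates on the graphs, with multipliers $e^{\pm\lambda'}$. The function $\lambda(s'-s)-\lambda'$ is $o(\lambda)$ and vanishes at the saddle. By Schwarz's lemma we can normalize so that $\xi^{u}=e^{\lambda s+o(1)}$ and $\xi^{s}=e^{-\lambda s+o(1)}$. For $x_{n_-}$ in the first part and $x_{n_+}$ in the last part, put
\[
\Pi=\xi^u(x_{n_-})\,\xi^s(x_{n_+})\,e^{\lambda'(n_+-n_-)} .
\]
This is a holomorphic function on $\cC$ without zeros. Let $\Pi_0=1+o(1)$ be its value at a real orbit.

\emph{Step 2: the set $\cC\cap\{|\Pi|\le|\Pi_0|\}$ is compact.} An admissible orbit that is not entirely on the graphs leaves the unstable graph at a distance $O(1/\eta)$ from a pole. Otherwise it would have entered $\Diamond$, or reached $\Re\theta\le-\pi/2$. Likewise it enters the stable graph near that pole. So the bound on $\Pi$ implies that its middle part has $o(1/\lambda)$ points.

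Hence any sequence in our set has a subsequence converging to an orbit that satisfies the defining inequalities weakly. A point of this orbit on the edge of one graph lies inside the other graph, or in $\cB$ or its conjugate. It remains to show that the inequalities are strict.

\emph{The sides.} Suppose that $\min\Re\vartheta_n\in[-\pi/4,-\pi/8]$. At the minimum $\Re(\Delta_n-\Delta_{n-1})\ge0$. But there $\Im k(Z_+)\ge(\sin\frac\pi8-\frac1{10})\|Z_+\|$ and $\Re\sin\vartheta\le-\sin\frac\pi8\cosh\Im\vartheta$. This contradicts \eqref{eq:second} in the middle part, and \eqref{eq:pend} on the graphs. The other side is symmetric.

\emph{The bottom.} The middle part begins and ends where $|Z_+|\asymp\eta^2$, hence above $y_1+1$. Suppose that its lowest point has $\Im\vartheta=y_1$. Below $y_1+1$ the second differences are $O(K)$, so $\Im\Delta_n=O(K)$ at that point. To rise by $1$ then takes at least $1/(C\lambda)$ steps, which is too many.

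\emph{The top and the bound on $I$.} We have $|\Re\Delta_n|<8$, and in the middle part $|\Delta_n-\Delta_{n-1}|\le2me^{\Im\vartheta_n-y_2}$. If $\Im\Delta_n<-m/10$, then by induction $\Im\Delta$ stays below $-m/20$, because $\sum_{j\ge1}2me^{-jm/20}<m/20$. This is impossible, since $\Delta=o(1)$ on the stable graph. The same argument backwards excludes $\Im\Delta_n>m/10$. Thus $|\Delta_n|\le m/10+8$, and $|I_n|<10^5$. At a point with $\Im\vartheta=y_2$ we would get $|k|\le m/5+17<2m/5$, a contradiction.

So the limit orbit is admissible. It belongs to $\cC$ by the identity theorem.

\emph{Step 3.} On the component of $\cC$ that contains the real orbits, $|\Pi|$ attains its minimum. So $\Pi$ is constant there, and the component is compact. Being open in the torus, it is the whole torus. But the real lower branch reaches $\theta=-\pi$ and is not admissible. This contradiction ends the proof.
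\end{proof}

\section{The elliptic problem}\label{sec:ell}

\subsection{The Melnikov sum}

By \eqref{eq:S}, the integral of $\Omega e^{it}$ over successive returns is, up to boundary terms and a constant phase, the sum
\begin{equation}\label{eq:mel}
\sum_nf(x_n)e^{i\Psi_n},\qquad \Psi_0=0,\quad\Psi_{n+1}-\Psi_n=T(x_n).
\end{equation}
Now let $(T,f)$ refer to $\cR$. Two kinds of changes affect only the boundary terms and the phase:
\[
(T,f)\mapsto(T+\chi\circ\cR-\chi,\ fe^{-i\chi}),\qquad f\mapsto f+e^{iT}\chi\circ\cR-\chi .
\]
We call them \emph{coboundaries}. If $f$ vanishes at the saddle, then $M\ne0$ exactly when the sum \eqref{eq:mel} along the homoclinic orbit is non-zero. The value of $T$ at the saddle is congruent to the period.

By the solution operator of Lemma~\ref{lem:box}, coboundaries with $\chi=O(Q^{-2})$ make the corresponding pair for $F$ vanish. Then $T$ and $f$ are periodic in $\theta$. The map $\cR$ moves points by $O(Q^{1/3})$, which is much less than the size of the flow box. So these coboundaries change $T$ and $f$ by $o(Q^{-2})$.

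We shall use one more hypothesis on a standard sequence.

\medskip
(H3) {\em There is a positive $\alpha\to0$ such that the following holds, up to coboundaries and a constant factor in $f$. In the small case, $\alpha=o(\eta)$, and on $|Z_\pm|\le\eta^2$, $|I|\le1$,
\[
T=\alpha\bigl(1+\cE+O(|Z_+|+|Z_-|)\bigr),\qquad f=f_+Z_++f_-Z_-+\cE,
\]
with bounded constants such that $f_++f_-=2$. In the large case, $T/\alpha\to1$ and $f\to K\cos\theta$ on the domain of {\rm(H1)}.}

\begin{lemma}\label{lem:cocycle}
In cases {\rm(I)} and {\rm(II)}, {\rm(H3)} holds. In case {\rm(III)} there is a positive $\alpha\to0$ such that, up to coboundaries and a constant factor in $f$,
\[
T/\alpha=1+\bigl(k(Z_+)+k(Z_-)\bigr)/A,\qquad f=k(Z_+)+k(Z_-),
\]
with errors at most $C_*|c|+o(1)$ on the domain of Lemma~\ref{lem:pass}.
\end{lemma}

\begin{proof}
Follow the orbit in the proof of Lemma~\ref{lem:pass}, and let $(T_j,f_j)$ be the contributions of the single returns. In all cases $\sum|T_j|=O(1/Q)$ and $\sum|f_j|=O(Q^{-5/3})$. So $(T,f)=\sum(T_j,f_j)+o(Q^{-2})$.

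In cases (I) and (II), Proposition~\ref{prop:W}(b) and \eqref{eq:pos} give
\[
Q^2(T,f)=\mu\omega Q^3\sum_{m\in\ZZ}\bigl([V_T]_{mQ},[V_f]_{mQ}\bigr)e^{-imQ\hat\sigma}+o(1).
\]
Put $\alpha=\mu\omega Q[V_T]_0\asymp Q^{-2}$. The terms with $|m|\ge2$ are $O(Q^{1/3}|z_\pm|^2)$, which is negligible for $|Z_\pm|\le Q^{-2}$. Subtracting a multiple of $e^{iT}-1$ replaces $V_f$ by $V$. Now (H3) follows from Proposition~\ref{prop:W}(d).

In case (III) put $\alpha=\mu\omega\cA_TQ/(2\rho)$. We have
\[
\sum_j\frac1{b(\hat\sigma_j)}=\frac Q{2\rho}\Bigl(1+\sum_{m\ge1}(z_+^m+z_-^m)+o(1)\Bigr).
\]
Since $|b|\ge\rho\delta$, the bounds on $\xi_j$ and on $Y_j-Y^0$ give the formula for $T$.

For $f$, write $f_j=i\Delta_j(G+1/G)+g_j$. The first terms add up to $Q^{-2}(C_1(I'-I)+o(1))$ for a constant $C_1$. Their partial sum over $|\sigma_j|\le\epsilon_0$ is $O(Q^{-2})$, and each of them is $O(\mu/\delta_j)$. Also $E(\sigma_j)=E(\hat\sigma)+O(\delta_j)$ and $E(\hat\sigma)\to1$. By Proposition~\ref{prop:W}(e), the $g_j$ with $|\sigma_j|\le\epsilon_0$ therefore contribute $O(\epsilon_0|\log\epsilon_0|)+o(1)$ to $Q^2f$.

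The remaining $g_j$ form a Riemann sum of their first order part. On the real axis this part is $O(\mu l)$ near zero and has mean $\mu\omega[V_f]_0$. Letting $\epsilon_0\to0$, we get
\[
Q^2f=C_0+C_1(I'-I)+o(1),\qquad C_0\neq0 .
\]
Remove the second term by the coboundary of a multiple of $I$, and divide by $C_0$. Then subtract $(e^{iT}-1)/(i\alpha)$ and multiply by $-A$.
\end{proof}

\subsection{The Melnikov sum does not vanish}

\begin{proposition}\label{prop:active}
For all but finitely many terms of a standard sequence that satisfies {\rm(H3)}, the saddle has a transverse homoclinic orbit with $M\ne0$.
\end{proposition}

\begin{proof}
Redefine $\alpha$ as the value of $T$ at the saddle. Subtract a multiple of $e^{iT}-1$ so that $f$ vanishes there. We first show that $M\ne0$ for one of the crossings of Proposition~\ref{prop:cross}.

In the large case the sum \eqref{eq:mel} converges to $K\sum(\cos\theta_n-1)<0$. In the small case, for $|\upsilon|\le2$,
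\[
T=\alpha+O(\alpha\iota),\qquad f=\nu I+\tfrac K2f_+(e^{-i\theta}-1)+\tfrac K2f_-(e^{i\theta}-1)+o(\zeta),
\]
with an unknown constant $\nu=o(1)$.

\emph{First case: $\alpha/\lambda\to\beta<\infty$.} Along the upper and lower real homoclinic orbits, \eqref{eq:mel} is a Riemann sum, equal to
\[
-2\lambda\int\frac{e^{i\beta x}dx}{\cosh^2x}\ \pm\ \Bigl(2\nu\int\frac{e^{i\beta x}dx}{\cosh x}+C'\lambda\Bigr)+o(\lambda+|\nu|),
\]
with $C'$ bounded. Both integrals are non-zero. If $\nu/\lambda$ is unbounded, the term in $\nu$ dominates. Otherwise the two sums add up to a quantity of exact order $\lambda$. So one of them is non-zero.

\emph{Second case: $\alpha/\lambda\to\infty$.} Subtract the coboundary of $\nu I/(e^{i\alpha}-1)$. This removes the term $\nu I$ and changes $f_+$ and $f_-$ by opposite amounts. After dividing $f$ by a constant, and exchanging the branches if necessary, we have $\nu=0$, $f_+=1$ and $|f_-|\le1$.

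Define $w^u$ on the unstable graph as the part $n<0$ of \eqref{eq:mel}, and $w^s$ on the stable graph as minus the part $n\ge0$. Both are $O(\iota)$, and their graphs are invariant under the extension $w'=e^{-iT}(w+f)$ of $\cR$. Suppose that $M=0$. Then the two curves
\[
s\longmapsto(\upsilon^{u},w^{u}/\iota),\qquad s\longmapsto(\upsilon^{s},w^{s}/\iota)
\]
meet at a real point $s=O(1)$. We claim that they differ by $O(e^{-y/C})$ at $s=s_*-iy$, for $1/\alpha\le y\le|s_*|$.

Work on $|s-s_*+iy|\le y/C$, $|\upsilon-1|\le1/2$, with the coordinates $x=(s/y,\upsilon,w/\iota)$. The extended map moves the first two coordinates by $O(1/y)$. It moves the third by an affine function of itself with coefficients $O(\alpha)$. Let $N=\lfloor\epsilon_0y\rfloor$, with $\epsilon_0$ small and fixed. By Cauchy's estimates, the $n$-th difference $\Delta^nx$ along an orbit, for $n\le N$, is at most $(Cn/y)^n$ in the first two coordinates and $C(C\alpha+Cn/y)^n$ in the third.

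Consider the Newton polynomial $x(\kappa)=\sum_{n\le N}\binom\kappa n\Delta^nx$ for $|\kappa|\le10N$. Its first two coordinates stay in our domain, and the third is $O(e^{C\alpha N})$. If $x$ lies on one of the two invariant curves, the equations of this curve vanish at $x(0),\dots,x(N)$. By Schwarz's lemma their derivative at $\kappa=0$ is $O(e^{-N})$.

So both curves are tangent, up to $O(e^{-y/C})$, to the same vector field $\sum_{1\le n\le N}(-1)^{n-1}\Delta^nx/n$. The $s$-component of this field is $\upsilon+o(1)$. Its other components are $O(\alpha)$, together with their derivatives in $\upsilon$ and $w/\iota$. The difference $X$ of the two curves therefore satisfies
\[
|dX/ds|\le C\alpha|X|+Ce^{-y/C}.
\]
Since $\alpha\to0$, Gronwall's inequality proves the claim.

At $s=s_*-i/\alpha$ the claim gives $w^u-w^s=o(\alpha)$. On the other hand, $\frac K2e^{-i\theta}\sim2(s-s_*)^{-2}$ near $s_*$, and $s$ advances by $1+o(1)$ in each step. By dominated convergence,
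\[
\frac{w^u-w^s}\alpha\longrightarrow2\int_{-\infty}^\infty\frac{e^{ix}\,dx}{(x-i)^2}=-4\pi\exp(-1)\ne0 .
\]
This contradiction shows that $M\ne0$.

\emph{Transversality.} If the crossing is not transverse, we pass through it twice (compare \cite{CR}). In Moser's coordinates \cite{Mos} near the saddle, the map is $(\xi_1,\xi_2)\mapsto(\mathsf m\xi_1,\xi_2/\mathsf m)$, where $\mathsf m>1$ is an analytic function of $x=\xi_1\xi_2$. Let $j$ be the odd order of the crossing. The arc of unstable manifold that returns near the saddle is parametrized by $x$, with $\xi_2$ a non-vanishing analytic function of $x^{1/j}$. Likewise $\xi_1$ is such a function on the arc of stable manifold that is about to leave.

The $n$-th image of the first arc meets the second one where $\mathsf m(x)^nx=\xi_1(x)\xi_2(x)$. For large $n$ this equation has an exponentially small root. The root is simple, since $1/x$ dominates the logarithmic derivative. The Melnikov sum of the resulting transverse orbit is $M(1+e^{i(n\alpha+{\rm const})})+o(1)$ as $n\to\infty$. It is non-zero for suitable $n$.
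\end{proof}

\subsection{Proof of Theorem~\ref{th:family}}\label{sec:choice}

We claim that, for every large enough $\Lambda_*$, there is $\omega_*$ such that the following holds for $p/q\ge\omega_*$: in every sequence of case (III), all but finitely many terms have a unique fixed point in $|\theta|,|I|<1/10$, and it is an active saddle with $|\theta|,|I|<1/20$.

Otherwise, take a sequence of bad values $\Lambda_*\to\infty$. For each one choose $p/q$ so large, and then a bad term so far along its sequence, that $h$, $y_0$, $\alpha$ and the errors $C_*|c|+o(1)$ in Lemmas~\ref{lem:pass} and~\ref{lem:cocycle} are less than $1/\Lambda_*$. In the resulting sequence $k(Z)\to Z$, and $\limsup K\le1000$ because $J\le J_1$. So a subsequence is standard and satisfies (H3), with $\eta\to0$ slowly if $K\to0$. This contradicts Proposition~\ref{prop:active} and the description of the saddle.

Fix such $\Lambda_*$ and $\omega_*$. In cases (I) and (II), Proposition~\ref{prop:active} applies directly. Every sequence $\mu\to0$, $J\in[J_0,J_1]$ has a subsequence in one of the three cases. So for small $\mu$ every level in $[J_0,J_1]$ carries an active saddle $\gamma_J$. By its local uniqueness and the implicit function theorem, it depends smoothly on $J$. Its points on the section are $o(1)$-close to the points $\sigma\in2\pi\ZZ/Q$, $\omega=P/Q$. This gives the remaining assertions.\qed

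\section{Existence of escaping orbits}\label{sec:esc}

\subsection{Drift along the resonance}

Fix a small $\mu$. Take a local section to the orbits $\gamma_J$, with coordinates $(\xi_1,\xi_2,J)$ in which the local stable and unstable manifolds are $\xi_1=0$ and $\xi_2=0$. Choose one function $w$ in Definition~\ref{def:active} for the whole family, and put $j=H/e_0+\Im(we^{it})$. Then
\[
\frac{dj}{dt}=-\Im\bigl((\Omega-\dot w-iw)e^{it}\bigr)+O(e_0).
\]
As $e_0\to0$ and $e_0j\to J$, the flow in the variables $(\xi_1,\xi_2,t,j)$ converges, in $C^1$ over bounded times, to a skew product over the circular flow on the level $J$.

Let $C_0$ be larger than the slopes of the local strong unstable leaves of these skew products. Call a curve \emph{horizontal} if it is a $C_0$-Lipschitz graph over $|\xi_1|\le\epsilon_0$ with $|\xi_2|\le\epsilon_0$. Its \emph{height} is the value of $j$ at $\xi_1=0$. Curves are propagated in a similar way in \cite{CG23}.

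\begin{lemma}\label{lem:drift}
Let $\epsilon_0$, and then $e_0$, be small enough. Every horizontal curve with $e_0j\in[J_0,J_1]$ has a forward image containing a horizontal curve whose height is larger by an amount between $1/C$ and $C$, with $C$ independent of $e_0$.
\end{lemma}

\begin{proof}
By compactness, finitely many local families of transverse homoclinic orbits with $M\neq0$ cover $[J_0,J_1]$. Consider first the skew product. Take the piece of the curve that turns $n$ times around $\gamma_J$, follows the homoclinic orbit, and turns $n'$ more times. By the inclination lemma, for $n,n'\ge n_0$ its image is $C^1$-close to a strong unstable leaf. So it contains a horizontal curve. The number $n_0$ is uniform.

The height changes by $-\Im(Me^{i(t+n\alpha)})$, for a suitable phase of $M$, up to an error that is small with $\epsilon_0$ and $1/n_0$. Since $0<\alpha<1$, some $n\in[n_0,n_0+7/\alpha]$ makes the change at least $|M|/2$. All these times are bounded, so the conclusion persists for small $e_0$.
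\end{proof}

\subsection{From the resonance to Jupiter}\label{sec:reach}

\begin{lemma}\label{lem:reach}
On the section $\psi=\pi$, the unstable manifold of $\gamma_{J_1}$ contains an arc near $\sigma=0$ along which $Q^2b$ runs through $[-1/2,1/2]$ and $|d\sigma|\le CQ|db|$.
\end{lemma}

\begin{proof}
Consider graphs $I=I(\theta)$ of slope at most $2$ over intervals of length $4\pi$. The unstable manifold contains one, since $\cR$ is close to the standard map with $K=1000$. Given such a graph, let $I^0$ be one of its values of $I$, and use \eqref{eq:real} on a subinterval congruent to $[2\pi/3,\pi]$.

As long as $D\ge-2$ and $I^0\ge0$, we have $0<\cosh\sqrt D\le A/1000+1$. So the increment of $I$ in \eqref{eq:real} has derivative at most $-400$ on this subinterval, and it vanishes at $\pi$. The part where it lies in $[100,200]$ has an image containing a new graph of the same kind, on which $I$ is larger by at least $50$.

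By \eqref{eq:Y0}, each step lowers $D$ by an amount of exact order $|c|$. After a number of steps that is bounded as $\mu\to0$, we have $-1.1\le D\le-1$. Now take $\theta\in[1/2,3/2]$ and stop at the iterate $j=0$. By Remark~\ref{rem:real}, $(Q\sigma,Q^2b)$ is $C^1$-close to $(\theta,\theta^2+D)$ there.
\end{proof}

\subsection{Close encounters}

Write $J=(U^2-3)/2$. For $\mu=0$, $U$ is the speed relative to Jupiter at a collision. The relative velocity is $(G-1,\dot r)=U(\cos\beta,\sin\beta)$. We let $U$ range over a compact subinterval of $(0,1)$ whose interior contains $1/2$ and the limit of the value at $J_1$. In this subsection $j=H/e_0$, so that $dj/dt=-\Omega\sin t$ in the limit $e_0\to0$.

An orbit that enters a fixed small disc around Jupiter has \emph{incoming elements} $(\mathsf b,\beta,t,j)$. They are taken at the closest approach of the Keplerian orbit that osculates at the entrance, and $\mathsf b$ is the signed distance to Jupiter. \emph{Outgoing elements} are defined in the same way. A curve is \emph{aimed} if its incoming elements form a $\mu^{-1/2}$-Lipschitz graph over $|\mathsf b|\le\mu^{3/4}$.

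\begin{lemma}\label{lem:fan}
Fix $\epsilon_0>0$. Let $\mu\to0$, with $e_0$ small enough in terms of $\mu$. An aimed curve contains two arcs that avoid collision and whose outgoing elements are $o(1)$-close in $C^1$ to
\[
\varsigma\longmapsto(0,\beta+\varsigma,t,j),\qquad\epsilon_0\le|\varsigma|\le\pi-\epsilon_0,
\]
where $\beta,t,j$ are the incoming elements at $\mathsf b=0$.
\end{lemma}

\begin{proof}
By continuity it suffices to treat the limit $e_0=0$. Describe a passage by the values $(\beta_0,t_0,j_0)$ at the true closest approach, and by the deflection $\varsigma$ of the osculating hyperbola around Jupiter. For $|t-t_0|\le\sqrt\mu$ the orbit follows this hyperbola with a velocity error $O(\sqrt\mu)$, because the other forces are bounded. Outside this interval the total impulse due to Jupiter is $O(\sqrt\mu)$. The distance to Jupiter is comparable to $\mu+|t-t_0|$. So the two Keplerian orbits pass within
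\[
O(\mu)+C\int\frac{\mu|t-t_0|\,dt}{(\mu+|t-t_0|)^2}=O(\mu|\log\mu|)
\]
of Jupiter, and their other elements are $(\beta_0\mp\varsigma/2,t_0,j_0)+O(\sqrt\mu)$. These estimates also hold for slightly complex data, and hence in $C^1$.

Since $\mu^{-1/2}\cdot\mu|\log\mu|\to0$, the condition of lying on the aimed curve determines $(\beta_0,t_0,j_0)$ as a function of $\varsigma$ by contraction. Along the resulting arcs the incoming $\beta,t,j$ are constant up to $o(1)$ in $C^1$.
\end{proof}

A Keplerian orbit that leaves Jupiter with $G<1$ and $\dot r\ne0$ is an ellipse. It crosses the unit circle at the true anomalies $v$, where it starts, and $-v$.

\begin{lemma}\label{lem:arcs}
For each $U$, a dense set of directions $\beta\in(\pi/2,3\pi/2)$ has the following property. The Keplerian orbit meets Jupiter again, for the first time at the anomaly $-v$, and $\partial\mathsf b/\partial\beta\ne0$ at this collision.
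\end{lemma}

\begin{proof}
The anomaly $-v$ is reached at the times $t_0(\beta)+2\pi na^{3/2}$, where $t_0$ is odd about $\beta=\pi$. There is a collision when
\[
\Xi_n(\beta)=2\pi na^{3/2}+t_0-(2\pi-2v)\in2\pi\ZZ,
\]
and it is transverse when $\Xi_n'\neq0$. The odd part $t_0-(2\pi-2v)$ is not zero, because the angular velocity at $\beta=\pi$ is $1-U\neq1$. So no $\Xi_n$ is constant. Also $\partial_\beta a\ne0$ for $\beta\neq\pi$.

Take an interval away from $\pi$. For some $n_0$, $|\Xi_n'|\ge n/C$ on it for all $n\ge n_0$. Shrink the interval so that it contains no collision with $n<n_0$. It still contains collisions with large $n$, and all of them are transverse. The first collision of such an orbit is at $-v$. Indeed, a collision at $v$ after $n'$ revolutions makes the relative motion periodic, so that any later collision with index $n$ is preceded by one with index $n-n'$.
\end{proof}

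\begin{proof}[Proof of Theorem~\ref{th:escape}]
By Lemmas~\ref{lem:fan} and~\ref{lem:arcs}, an aimed curve can be sent along any such arc whose initial direction is not within $2\epsilon_0$ of the incoming direction or its opposite. The image contains a new aimed curve.

The arc ends at a time $t'\equiv t-2v$. At both ends $\cU=i(2J+G+1/G-1/2)$. Fix $c_0>0$ such that $G+1/G-2\ge2c_0$ when $v=\pm3\pi/4$, and put $\tilde\jmath=j+(2J+3/2+c_0)\cos t$. By \eqref{eq:S}, $\tilde\jmath$ increases along the arc by
\[
(G+1/G-2-c_0)(\cos t-\cos t')+o(1).
\]
If $\cos t\ge-1/2$, choose $v$ near $3\pi/4$ or $-3\pi/4$ so that $\cos t'$ is near $-|\sin t|$. Both factors are then positive. If $\cos t<-1/2$, choose $v$ near $\pi/2$, so that $G$ is near $1$ and $\cos t'$ is near $-\cos t$. Both factors are then negative.

In each case there is an interval of directions, of length bounded below, on which the gain is at least $c_0/4$. This fixes $\epsilon_0$. By compactness, finitely many local families of arcs serve for all $U$, $t$ and incoming directions. So, for small $\mu$ and then small $e_0$, an aimed curve can be carried in $O(1/e_0)$ steps to the level $U=1/2$.

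There we choose a small positive outgoing direction $\beta$. The Keplerian energy $J+G$ is then close to $1/8$, and the orbit follows an outgoing hyperbola for as long as we wish. It escapes by the criterion in Section~\ref{sec:full}.

It remains to produce the first aimed curve. Start with a horizontal curve at $e_0j=J_0$. Let it turn around $\gamma_{J_0}$ so many times that the piece we keep passes through the given open set. By Lemma~\ref{lem:drift} we reach $e_0j=J_1+O(e_0)$. Further turns make the curve as close in $C^1$ to a strong unstable leaf as we wish.

Now follow the arc of Lemma~\ref{lem:reach}. For Keplerian orbits $\mathsf b/b$ is analytic and non-zero. Since $Q^{-2}\gg\mu^{3/4}$ and $Q\ll\mu^{-1/2}$, we get a graph over $|\mathsf b|\le\mu^{3/4}$ with the required slope in $\beta$. The slopes in $t$ and $j$ are bounded independently of $e_0$. In the limit $e_0=0$ these two variables do not act on the others, and each encounter expands the parameter $\mathsf b$ by a factor at least $\mu^{-9/10}$. So after a bounded number of encounters the curve is aimed.
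\end{proof}

\subsection{The full three-body problem}\label{sec:full}

Let $x$ join the Sun to the first planet, and let $y$ join their center of mass to the second planet. While $|x|\le2$ and $|y|$ is large, $\frac{d^2}{dt^2}|y|\ge-C|y|^{-2}$, and the Keplerian motion of $x$ is perturbed by a force $O(|y|^{-3})$. Suppose that at some time $|y|$ exceeds a large absolute constant, $\frac d{dt}|y|>1/3$, and the osculating ellipse of $x$ is close to a unit circle. Integrating these bounds shows that $\frac d{dt}|y|>1/4$ forever, and that the ellipse of $x$ stays close to a unit circle. This escape criterion is an open condition, in the plane and in space.

\begin{proof}[Proof of the Main Result]
Put $a_*=(1+1/\omega_*)^{2/3}$. Moving the given state slightly within $\mathcal V$, we may assume that $e>0$ and $a=(1+q/p)^{2/3}$ with $p/q\ge\omega_*$. A change of the unit of time reduces the problem with $m_2=0$ to the restricted problem with $\mu=m_1/(1+m_1)$.

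Apply Theorems~\ref{th:family} and~\ref{th:escape} with $e_-=e$, and fix a small $e_0>0$. After a rotation of the plane, we obtain an orbit that starts in $\mathcal V$, has no collision, and satisfies the escape criterion at a finite time. The heliocentric equations depend regularly on $m_2$. So the same holds for all small $m_2>0$ and all nearby initial conditions. On this open set $|y|\to\infty$ uniformly, so its points are wandering.
\end{proof}

\appendix
\section{The perturbing function in the complex domain}\label{app}

We prove Proposition~\ref{prop:W}.

\subsection{Contours of integration}

Along a Keplerian orbit $\ell=\sigma-\omega\psi$. Hence
\[
N_\pm:=\omega\log(re^{\pm i\phi})=\varphi(\pm u)\pm i\sigma,\qquad\varphi(u)=\omega\log r+i\omega(v-\ell)-i\ell .
\]
The singular part of $R$ is $(e^{N_+/\omega}-1)^{-1/2}(e^{N_-/\omega}-1)^{-1/2}$. During one return it is singular only where $N_+N_-=0$. Put $\varepsilon=\omega e$. As $\omega\to\infty$, $\omega\log a\to2/3$ and
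\[
\varphi(u)=\omega\log a-iu-\varepsilon\cos u+2i\varepsilon\sin u+O\bigl(\varepsilon\cosh(\Im u)/\omega\bigr).
\]
This holds with derivatives, uniformly where $\varepsilon\cosh\Im u$ is bounded. We call $\omega=\infty$ the \emph{Hill limit}. The strict inequalities that we verify there persist for large $\omega$, uniformly in $e$.

Let $\chi(y)=\varphi(iy)$, let $y_c>0$ solve $r(iy_c)=1$, and put $\tau=-\chi'(-y_c)$. In the Hill limit,
\[
\chi'=1-\varepsilon(\sinh y+2\cosh y),\qquad\varepsilon\cosh y_c=\tfrac23,\qquad\tau=\tfrac13-\sqrt{\tfrac49-\varepsilon^2}.
\]
So $\chi'$ is concave and $\chi'(y_c)<0$. Let $\rho$ be the maximum of $\chi$ on $[-y_c,y_c]$. It is attained at a single point $y_*$. This is a critical point if $\tau<0$, and it is $-y_c$ if $\tau\ge0$.

The equation of motion $\ddot z+2i\dot z=z(1-r^{-3})$ for $z=re^{i\phi}$ shows that $\tau=0$ implies $\chi''(y_*)=0$, for every $\omega$. We call this the \emph{degenerate point}. In the Hill limit $\tanh y_*=-1/2$ and $\chi'''=-1$ there, and $\chi''(y_*)\le-\tau/C$ for small $\tau>0$. Apart from this point, $\chi''<0$ between $0$ and $y_*$.

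For $y$ between $0$ and $y_*$ consider the contour
\[
\cC_y:\quad u=x+iy-i\epsilon_1\varepsilon\sinh y\,(1-\cos x),\qquad x\in\mathbb R,
\]
with a small fixed $\epsilon_1>0$. We claim that, for $x\notin2\pi\ZZ$,
\begin{equation}\label{eq:contour}
\Re\varphi(u)>\chi(y),\qquad\Re\varphi(-u)>-\chi(y).
\end{equation}

For the first inequality divide the difference by $1-\cos x$. In the Hill limit with $\epsilon_1=0$ the quotient is $-\chi''(y)$. It is comparable to $\varepsilon\cosh y$ away from the degenerate point, which suffices there. Near that point put $\epsilon_2=\epsilon_1\varepsilon|\sinh y|$. The quotient is
\[
-\chi''(y)+\epsilon_2\chi'(y)+c_1(1-\cos x),\qquad c_1\ge\epsilon_2/2-O(1/\omega).
\]
It is positive, since $|\chi'(y)|\le-C\chi''(y)$ for $y\ge y_*$.

For the second inequality, in the Hill limit with $\epsilon_1=0$ the difference is affine in $\cos x$. It equals $\frac43-2\varepsilon\cosh y\ge0$ at $x=0$, and $\frac43-4\varepsilon\sinh y\ge0$ at $x=\pi$. The first value is $2\omega\log r(iy)$ for every $\omega$. It vanishes only at $y=-y_c$, where the second value is at least $4/3$. The second value vanishes only in the limit $\varepsilon\to0$, $\varepsilon e^y\to2/3$. There the first value is $2/3$, and bending the contour adds a positive quantity of order $\epsilon_1$ near $x=\pi$. This proves \eqref{eq:contour}.

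For $0\le\Im\sigma<\rho$, choose $y$ continuously so that $\chi(y)$ is slightly larger than $\Im\sigma$, with $y=0$ for small $\Im\sigma$. Then $\Re N_\pm>0$ on $\cC_y$. Join $\cC_y$ to the two ends of the return by vertical segments, on which $\phi$ is close to $\pm\pi$. This continues our integrals to the strip. The contour $\cC_{y_*}$ continues them across its boundary, except at $\sigma\in i\rho+2\pi\ZZ$. Near $\sigma=i\rho$ only a neighborhood of $u=iy_*$ matters. The lower half of the strip is symmetric.

\subsection{Estimates near the singularities}

Let $\Sigma$ consist of the values of $\sigma$ near $i\rho$, with $\Im\sigma\ge\rho$, at which two zeros of $N_+N_-$ near $iy_*$ coincide, together with their conjugates and translates. Two zeros on opposite sides of the contour can only merge at a point of $\Sigma$. In cases (I) and (III) there are only two zeros, and $\Sigma=\pm i\rho+2\pi\ZZ$.

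In case (II) there is an analytic coordinate $\mathsf w$, real and increasing along the imaginary $u$-axis, in which \cite{CFU}
\begin{equation}\label{eq:cubic}
\varphi=\varphi_0-\mathsf w^3/3-\tau_1\mathsf w .
\end{equation}
Let $\mathsf w_c$ be the point where $r=1$. Both $\tau_1$ and $\mathsf w_c$ vanish at $\tau=0$. The Hill limit shows that they are positive multiples of $\tau$. For $\tau>0$ the two critical points add to $\Sigma$ two points with $|\Re\sigma|\asymp\tau^{3/2}$ and $\Im\sigma-\rho\asymp\tau^2$. For $\tau\le0$ nothing is added. This proves \eqref{eq:34}.

Next we show that in cases (I) and (II) the contour can be deformed so that
\begin{equation}\label{eq:L}
|N_\pm|\ge\delta/C,\qquad\int|\nabla^nR|\,|dt|\le C\delta^{-n}\bigl(\delta^{1/3}+|\tau|^{1/2}\bigr)^{-1}\quad(n=1,2).
\end{equation}
In case (II) put $\varrho=|\sigma-i\rho|^{1/3}+|\tau|^{1/2}$. The three zeros of $N_+$ have sum zero and largest modulus of order $\varrho$. The zero of $N_-$ is $o(\varrho)$. So on the scale $\varrho$ at most one pair of zeros is close. Deform the contour to stay at a distance of order $\varrho$ from the zeros, except where it has to separate a close pair. There let it follow the perpendicular bisector.

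Let $d_0$ be the distance between the zeros of that pair, and $x$ the arclength on the bisector. If both are zeros of $N_+$, then
\[
|N_+|\asymp\varrho(d_0+|x|)^2,\qquad|N_-|\asymp\varrho,\qquad\delta\le C\varrho d_0^2 .
\]
Otherwise
\[
|N_+|\asymp\varrho^2(d_0+|x|),\qquad|N_-|\asymp d_0+|x|,\qquad\delta\le C\varrho^2d_0 .
\]
For $|\mathsf w|\gg\varrho$ we have $|N_+|\asymp|\mathsf w|^3$ and $|N_-|\asymp|\mathsf w|$. Each part of the integral is thus $O(\varrho^{-1}\delta^{-n})$, which proves \eqref{eq:L}. Case (I) is the same computation with $\varrho=1$.

This gives the bounds on $W'$, $V_T$ and $V_f$, and the bound on $W$ by integration. For complex $|\mu|\le\delta^{7/3}/C$, Picard iteration along the contour gives a solution within $C|\mu|\delta^{-4/3}$ of the Keplerian one. Cauchy's estimate in $\mu$ then gives (b).

In case (III), solve $\phi=0$ for the time $t_c$, which is possible since $\dot\phi\to G-1>0$. The value of $r-1$ at $t_c$ is an even function of $\sigma$. By Weierstrass preparation it is a unit times $b=\sigma^2+d$. The zeros of $N_+$ and $N_-$ are simple and at a distance of order $|b|$ from each other. This gives the expansions of $W$ and $V_T$, with $\cA_T=\cA\,\partial_Gd>0$, where the derivative is taken at fixed $L$.

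In the Hill limit $\omega\phi=\sigma+u/3+\cdots$. So $\cA=6$, and $d\sim\omega(r_p-1)/3$, where $r_p$ is the pericenter distance. At fixed $J$ and $r_p=1$ we have $dr_p/dG=1/(G+1)$ and $dG=da/(2a^2)$. Hence $\partial_\omega d\sim-1/(18\omega)$.

On the contour, $|N_\pm|\asymp|b|+|t-t_c|$. For complex $|\mu|\le|b|/(Cl)$, Picard iteration gives a position error $O(|\mu|(l+|t-t_c|/|b|))$ and a velocity error $O(|\mu/b|)$. The same bounds compare the true orbit with the outgoing Keplerian orbit. So $\Delta\sigma$ and $T$ are $O(1)$, and the change $\Delta b$ of $b$ is $O(b)$, on this disc of values of $\mu$. By Cauchy's estimate their nonlinear parts in $\mu$ are $O(\epsilon^2)$, $O(\epsilon^2)$ and $O(b\epsilon^2)$. The formula for $\Delta\Gamma$ follows by taking nonlinear parts in
\[
d(\Gamma')-d(\Gamma)=\Delta b-2\sigma\Delta\sigma-(\Delta\sigma)^2 .
\]
Finally $\mu S=i\frac d{dt}(G+1/G)+O(\mu/(|b|+|t-t_c|))$. This gives the formula for $f$, with $E=e^{i(t_c-\varpi_0)}$. We have proved (a), (b) and (e), except for the assertion on $[V_f]_0$.

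\subsection{Fourier coefficients}

Let $\cX=\cX^r\partial_r+\cX^\phi\partial_\phi$ and $V_\cX=\frac1\omega\int(\cX R+\cX^0R)\,dt$. We assume that the coefficients are combinations of $1$ and $e^{\pm i\phi}$ with factors analytic in $u$. Together with (c) we prove
\begin{equation}\label{eq:mult}
[V_\cX]_Q=-Q\bigl(\mathsf s(\cX)+o(1)\bigr)[W]_Q,\qquad
\mathsf s(\cX)=\begin{cases}\omega(\cX^r/r+i\cX^\phi)&(\tau\le0),\\ i\omega(\cX^\phi-\dot\phi\,\cX^r/\dot r)&(\tau\ge0),\end{cases}
\end{equation}
where $\mathsf s$ is evaluated at $u=iy_*$, $\sigma=i\rho$. The two expressions agree at $\tau=0$.

In case (I) the pinch is simple, so $W=-(\cA+O(\rho+i\sigma))\log(\rho+i\sigma)$ plus an analytic function. Up to a factor $1+O(1/\omega)$,
\[
\cA=\bigl(\omega\log r(iy_*)\,|\chi''(y_*)|\bigr)^{-1/2}\quad(\tau<0),\qquad
\cA=2\bigl(\chi'(y_c)\chi'(-y_c)\bigr)^{-1/2}\quad(\tau>0).
\]
The quantities in brackets are bounded by an absolute constant. The number $\mathsf s(\cX)$ is the derivative of $\rho$ when the orbit is displaced along $\cX$. So the leading singularity of $V_\cX$ is $-\cA\mathsf s/(\rho+i\sigma)$. Darboux's method gives (c) and \eqref{eq:mult}.

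In case (II) the upper bound on $w_m$ follows from \eqref{eq:L}, by integrating $W''$ along $\Im\sigma=\rho-1/(mQ)$. Now let $n=Q$ or $2Q$, and $\mathsf k=n\omega\in\ZZ$. Euler's integral for the Laplace coefficients gives
\begin{equation}\label{eq:laplace}
[W]_n=\frac{1+\omega}{\pi\omega}\int_0^1\frac{x^{\mathsf k-1/2}dx}{\sqrt{1-x}}\oint\frac{e^{-n\varphi}\,d\ell}{\sqrt{r^2-x}} .
\end{equation}
The range $1-x\ge n^{-9/10}$ is negligible, and so is the part of the contour away from $iy_*$. In the coordinate \eqref{eq:cubic} the inner integral is
\[
\frac1i\int\mathsf h(\mathsf w)\,e^{-n\varphi}(\mathsf w-\mathsf w_x)^{-1/2}d\mathsf w,\qquad\mathsf w_x=\mathsf w_c+O(1-x),\quad\mathsf h(0)>0 .
\]
It is taken upwards, to the right of $\mathsf w_x$.

For $V_\cX$, a factor $e^{ij\phi}$ inserts $(x/r)^j$ in \eqref{eq:laplace}. The derivative $\partial_\phi$ inserts $-i(\mathsf k+j)$, and $\partial_r$ inserts $-(\mathsf k+j)/r-r/(r^2-x)$. Integrate the last term by parts, and recall that $\varphi'(\mathsf w_x)\to0$. We find the same kind of integral, with an amplitude equal to $-n(\mathsf s+o(1))\mathsf h$ at $\mathsf w_x$. So for \eqref{eq:mult} it suffices to show that the integral with constant amplitude is positive, and that freezing a bounded analytic amplitude at $\mathsf w_x$ causes a relative error $o(1)$.

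Put $\mathsf w=\mathsf w_x+(4n)^{-1/3}t$. With constant amplitude, the integral is a positive multiple of $n^{-1/6}e^{-n\varphi(\mathsf w_x)}\cG$, where
\[
\cG=\frac1{4\pi^{3/2}i}\int e^{t^3/12+\beta t^2+\xi t}\,t^{-1/2}dt,\qquad
\xi=4^{-1/3}n^{2/3}(\tau_1+\mathsf w_x^2),\quad\beta=4^{-2/3}n^{1/3}\mathsf w_x .
\]
For $\beta=0$ one has $\cG=\Ai(-\xi)^2$ \cite{Reid}. If $\xi\to-\infty$, the ordinary saddle point method gives the assertion, and $w_1,w_2\asymp|\tau|^{-1/2}$. If $\xi\le1$ is bounded, the assertion holds because $\beta\to0$ and $\Ai(-\xi)\neq0$, and then $[W]_n\asymp n^{-2/3}e^{-n\rho}$.

Let $\xi\ge1$. Here $\Ai(-\xi)$ has zeros, but $\beta\asymp n^{-1/3}\xi$ is positive. So $\cG$ is the convolution of $\Ai(-\xi)^2$ with a Gaussian of variance $2\beta$. Consequently
\begin{equation}\label{eq:G}
\cG\ge\xi^{-1/2}\min(1,n^{-1/3}\xi^2)/C,\qquad|\partial_\xi\cG|\le C\xi^{1/4}\cG^{1/2},
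\end{equation}
the second bound by the Cauchy--Schwarz inequality. The linear term of the amplitude contributes $O(n^{-1/3}\partial_\xi\cG)$. The quadratic remainder contributes $O(n^{-2/3}\xi^{1/2})$, as one sees on the paths of steepest descent from the branch point and through the two saddles. Both are $o(\cG)$, because $\xi=o(n^{2/3})$. This proves \eqref{eq:mult}.

The range $1-x\le1/n$ in \eqref{eq:laplace} gives $ne^{n\rho}[W]_n\ge n^{1/3}\cG/C\ge1/C$. If $\beta\xi$ is bounded below, \eqref{eq:G} also gives $w_1\ge w_*/C$. If $\beta\xi\to0$, then $\cG=\Ai(-\xi)^2+o(\xi^{-1/2})$. The modulus of $\Ai(-\xi)$ is of order $\xi^{-1/4}$, and its phase is $\frac23\xi^{3/2}$ plus a number in $[\pi/6,\pi/4]$ \cite[Ch.~11]{Olv}. Doubling $n$ doubles $\xi^{3/2}$. So the two phases cannot both be close to $\pi\ZZ$, and $w_1+w_2\ge w_*/C$. This proves (c).

\subsection{The non-degeneracy inequality}

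Let $\langle\cdot\rangle$ denote the average over $\ell$ and $g$. Put $c_n=4^{-n}\binom{2n}n$ and $m_n=\langle r^{-2n-2}\cos v\rangle$. An integration by parts shows that $m_n$ is a positive multiple, independent of $n$, of $n\int r^{1-2n}\sin^2v\,dv$. The Fourier coefficients of order $0$ and $1$ in $\phi$ of the singular part of $R$ are $\sum c_n^2r^{-2n-1}$ and $\sum c_nc_{n+1}r^{-2n-2}$. Using $\partial_Gr=G\cos v/e$ and $(2n+2)c_{n+1}=(2n+1)c_n$, we find
\[
-\frac eG\langle R_G\rangle=\sum_{n\ge1}p_n,\qquad-\langle Se^{-ig}\rangle=\sum_{n\ge1}\frac{p_n}{2n+2},\qquad p_n=(2n+1)c_n^2m_n>0 .
\]
The other two terms of $R$ do not contribute. So $[V_T]_0>0$. The second series stays finite as $e\to e_c$, since its integrand has only a logarithmic singularity. This completes (e).

Let $\kappa$ be the mean of $1/(2n+2)$ for the weights $p_n$. These weights are $nr_p^{-2n}$ times a decreasing sequence. By Jensen's inequality,
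\begin{equation}\label{eq:kappa}
\kappa\ge(1-r_p^{-2})/4 .
\end{equation}
Put
\[
\cX_0=\frac eG\partial_G=\cos v\,\partial_r-\sin v\,(r^{-1}+G^{-2})\partial_\phi,\qquad\cX_1=r\cos g\,\partial_r+2\sin g\,\partial_\phi-\cX_0 .
\]
The part of $Se^{-ig}$ that is even under $(\ell,g)\mapsto(-\ell,-g)$ is $\cX_1R+R\cos g$. Since $V=V_f+\frac eG\kappa V_T$, formula \eqref{eq:mult} reduces (d) to the inequality
\begin{equation}\label{eq:ineq}
\mathsf s(\cX_1)<\kappa\,\mathsf s(\cX_0).
\end{equation}

Let $\tau\ge0$. At the singular point $r=1$, $g=-v$, $\dot\phi=G-1$ and $\dot r=-i\varrho$, with $0<\varrho\le G-1$. Also $e\cos v=G^2-1$ and $e\sin v=G\dot r$. Hence
\[
\frac e\omega\mathsf s(\cX_1)=-\varrho\Bigl(G-\frac1G\Bigr)<0,\qquad
\frac e\omega\mathsf s(\cX_0)=\frac{(G-1)^2(G+1)}\varrho-\varrho\Bigl(G+\frac1G\Bigr)>0 .
\]

Let $\tau<0$, and put $X=e^{2iv}>0$. Now $e^{i\phi}=1/r$. Up to a common positive factor, $\mathsf s(\cX_0)$ and $\mathsf s(\cX_1)$ are
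\[
n_0=2+(1-X)\frac r{G^2}=2\,\frac{Gr-2+r^2/G}{Gr-1}>0,\qquad n_1=1-r^2X-(1-X)\frac r{G^2},
\]
where the second form of $n_0$ uses $\dot z=0$. In the Hill limit $0<X\le3$, $\varepsilon=2\sqrt X/(3+X)$, and
\[
n_0=3-X,\qquad\omega n_1=\frac{3-6X-X^2}{3(3+X)} .
\]
If $X\ge1/2$, then $n_1<0$. If $X\le1/2$, then $\omega n_1/n_0\le1/9$. In that case $\varepsilon<0.41$, so \eqref{eq:kappa} gives $\omega\kappa\ge\frac12(\frac23-\varepsilon)>1/8$ in the limit. This proves \eqref{eq:ineq} for large $\omega$, and completes the proof of Proposition~\ref{prop:W}.\qed

\end{document}
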